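\documentclass[11pt, a4paper]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}
\usepackage[margin = 2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bh}{\mathbf{h}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Graphs with no $K_{2,2}$ and no large independent set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
How small can the independence number of an $n$-vertex graph with no four-cycle be? Random graphs give $n^{2/3+o(1)}$, as Spencer showed in 1977. We construct graphs of girth at least five with independence number at most $n^{3/5+o(1)}$. In particular, $R(C_4,K_t)\ge t^{5/3-o(1)}$.

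It follows that there are $n$-vertex graphs with no induced $K_{2,2}$ whose cliques and independent sets all have size at most $n^{3/8+o(1)}$, and graphs with no induced $2K_2$ whose chromatic number is at least $\omega^{5/3-o(1)}$. The construction combines Sidon sets, folded Reed--Solomon codes and the counterexamples to the Alon--Saks--Seymour conjecture.
\end{abstract}

\section{Introduction}

Suppose that a graph $G$ has no induced $K_{2,2}=C_4$, and that its clique number $\omega(G)$ and independence number $\alpha(G)$ are given. How many vertices can it have?

An upper bound comes from the fact that such a graph cannot be dense unless it has a large clique. This was proved by Gy\'arf\'as, Hubenko and Solymosi~\cite{GHS} and sharpened by Holmsen.

\begin{proposition}[Holmsen,~\cite{Holmsen}]\label{holmsen}
If an $n$-vertex graph $G$ of edge density $\rho$ has no induced $K_{2,2}$, then $\omega(G)\ge(1-\sqrt{1-\rho})^2n$.
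\end{proposition}

\noindent Loh, Tait, Timmons and Zhou~\cite{LTTZ} and Illingworth~\cite{Illingworth} obtained results of this kind for every $K_{2,t}$. Together with Tur\'an's theorem, Proposition~\ref{holmsen} gives $n=O(\omega(G)\alpha(G)^2)$. The same estimate follows from an older result, usually stated for the complementary class of graphs with no induced $2K_2$.

\begin{proposition}[Wagon,~\cite{Wagon}]\label{wagon}
The vertices of a graph $G$ with no induced $K_{2,2}$ can be covered by $\binom{\alpha(G)+1}{2}$ cliques.
\end{proposition}

\noindent So $G$ has a clique or an independent set of size $\Omega(n^{1/3})$. Finding the best exponent here is the problem of Erd\H{o}s and Hajnal~\cite{EH} for $C_4$, and Gy\'arf\'as~\cite{Gyarfas} asked for the correct order of magnitude in Proposition~\ref{wagon}. For both problems the best examples come from the Ramsey number $R(C_4,K_t)$, for which the best published bounds are as follows.

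\begin{proposition}[Bohman--Keevash,~\cite{BK}; Szemer\'edi and Caro--Li--Rousseau--Zhang,~\cite{CLRZ}]\label{known}
There are constants $c_1,c_2>0$ such that, for all $t\ge2$,
\[
c_1\frac{t^{3/2}}{\log t}\le R(C_4,K_t)\le c_2\frac{t^2}{(\log t)^2}.
\]
\end{proposition}

\noindent The exponent $3/2$ goes back to Spencer~\cite{Spencer}. It corresponds to degree $n^{1/3}$, above which a random graph has more four-cycles than edges. Mubayi and Verstra\"ete~\cite{MuV} showed how to obtain Ramsey graphs by sampling vertices from pseudorandom graphs, an approach which has since been very successful for cliques~\cite{MaV,Bradac}. For $C_4$, however, sampling from an optimally pseudorandom graph and using the eigenvalue bound gives the exponent $3/2$ again. We raise the exponent to $5/3$.

\begin{theorem}\label{ramsey}
As $t\to\infty$, $R(C_4,K_t)\ge t^{5/3-o(1)}$.
\end{theorem}

\noindent Erd\H{o}s conjectured that $R(C_4,K_t)=O(t^{2-\varepsilon})$ for some $\varepsilon>0$ (see~\cite{CG}). Theorem~\ref{ramsey} does not decide this, but shows that $\varepsilon$ cannot exceed $1/3$. For the two induced problems we obtain the following. The exponents given by Proposition~\ref{known} are $2/5$ and $3/2$ respectively.

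\begin{theorem}\label{induced}
Let $\varepsilon>0$.
\begin{enumerate}[label=\textnormal{(\roman*)}, nosep]
\item For all large $n$, some $n$-vertex graph $G$ with no induced $K_{2,2}$ has $\max\{\alpha(G),\omega(G)\}\le n^{3/8+\varepsilon}$.
\item For all large $k$, some graph $G$ with no induced $2K_2$ has $\omega(G)\le k$ and $\chi(G)\ge k^{5/3-\varepsilon}$.
\end{enumerate}
\end{theorem}

\section{Notation, main result and organisation}

We write $\Gamma(v)$ for the set of neighbours of a vertex $v$, and $[k]$ for $\{1,\dots,k\}$. Logarithms are natural unless a base is shown. A \emph{biclique} is a complete bipartite graph. All the results above follow from a single construction, which also avoids triangles.

\begin{theorem}\label{main}
For every $\varepsilon>0$ and all sufficiently large $n$, there is an $n$-vertex graph $G$ containing neither $C_3$ nor $C_4$ with $\alpha(G)\le n^{3/5+\varepsilon}$.
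\end{theorem}

\noindent Here is an outline, in which $m$ is a large constant, $q$ is a large prime, and we ignore powers of $q$ whose exponent does not grow with $m$. The Cayley graph of a suitable Sidon set has $q^{4m}$ vertices and degree $q^{2m}$, and its independent sets have density at most $q^{-m}$. We glue together $q^m$ blown-up copies of it, called \emph{hubs}, so that each vertex lies in boundedly many hubs. The gluing is governed by a folded Reed--Solomon code. This ensures that a set which is independent in every hub has density at most $q^{-2m}$, rather than $q^{-m}$.

Gluing creates four-cycles that pass through several hubs. We destroy them by keeping only those edges which agree with a colouring of the pairs of hubs and with a labelling of the vertices. This costs a factor of only $q^{o(1)}$ in density, even inside sets of density $q^{-2m}$. A random sample of $q^{5m}$ vertices then has independence number at most $q^{3m}$.

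Theorems~\ref{ramsey} and~\ref{induced} are deduced in Section~\ref{sec:cor}. Section~\ref{sec:ingredients} sets up the labels, the Sidon set and the hubs. Section~\ref{sec:colour} constructs the colouring, and Section~\ref{sec:proof} contains the proof of Theorem~\ref{main}.

\section{Cliques and independent sets in graphs with no induced $K_{2,2}$}\label{sec:cor}

Theorem~\ref{ramsey} is immediate from Theorem~\ref{main}. For the induced problems we replace vertices by cliques.\begin{corollary}\label{blowup}
Let $\varepsilon>0$ and let $k$ be large in terms of $\varepsilon$. For every integer $w\ge2$, there is a graph with no induced $K_{2,2}$, independence number at most $k$, clique number at most $w$ and at least $wk^{5/3-\varepsilon}$ vertices.
\end{corollary}

\begin{proof}
Theorem~\ref{main} gives a graph of girth at least five with at least $3k^{5/3-\varepsilon}$ vertices and independence number at most $k$. Replace each vertex by a clique of size $\lfloor w/2\rfloor\ge w/3$ and each edge by a biclique. The independence number is unchanged and the clique number is at most $w$. Vertices of an induced four-cycle have distinct closed neighbourhoods, so they would come from four distinct vertices forming a cycle in the original graph.
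\end{proof}

\begin{proof}[Proof of Theorem~\ref{induced}]
We may assume $\varepsilon<1$. For (i), take $k=w=\lfloor n^{3/8+\varepsilon}\rfloor$. Then $k^{8/3-\varepsilon}\ge n$ for large $n$, and we pass to an induced subgraph on $n$ vertices. For (ii), take $w=2$ and pass to the complement, in which each colour class has at most two vertices.
\end{proof}

\section{Labels, Sidon sets and hubs}\label{sec:ingredients}

From now on we fix an integer $m\ge6$ and let $q$ be a large prime. Asymptotic notation refers to $q\to\infty$ with $m$ fixed. Set
\[
N=6m+3,\qquad s=5m+3,\qquad \Delta=4N^2,\qquad K=\bigl\lfloor\exp\bigl((\log q)^{3/4}\bigr)\bigr\rfloor .
\]

\subsection*{Labels}

Alon, Saks and Seymour conjectured that an edge-disjoint union of $k$ bicliques has chromatic number at most $k+1$. Huang and Sudakov~\cite{HS} disproved this, and G\"o\"os~\cite{Goos} gave superpolynomial examples. Balodis, Ben-David, G\"o\"os, Jain and Kothari proved the following with $2-o(1)$ in place of $3/2$.

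\begin{proposition}[Balodis et al.,~\cite{BBGJK}]\label{ASS}
For all large $k$, some edge-disjoint union of at most $k$ bicliques has chromatic number at least $\exp((\log k)^{3/2})$.
\end{proposition}

\begin{corollary}\label{labels}
There is a graph $\Lambda$, which is an edge-disjoint union of at most $K$ bicliques, and a probability measure $\nu$ on its vertices such that every independent set has measure at most $q^{-3m}$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{ASS} with $k=K$. Identifying vertices that lie in exactly the same sides of the bicliques does not change the chromatic number, so we may assume there are at most $3^K$ vertices. By the greedy covering bound~\cite{Lovasz}, the fractional chromatic number is at least $\exp((\log K)^{3/2})/(1+K\log3)\ge q^{3m}$. Linear programming duality gives $\nu$.
\end{proof}

\noindent A \emph{colour} is a triple $c=(J_c,L_c,R_c)$, where $J_c$ is a non-empty subset of $[\Delta]$ and $L_c,R_c$ are the two sides of one of these bicliques, in either order. Its \emph{reverse} is $\bar c=(J_c,R_c,L_c)\ne c$. The set $\cC$ of colours has size at most $2^{\Delta+1}K=q^{o(1)}$.

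\subsection*{The Sidon set}

Let $Q=q^{2m}$ and $S=\{(x,x^3):x\in\F_Q^*\}\subset\F_Q^2$, so that $S=-S$ and $0\notin S$.

\begin{lemma}\label{sidon}
No three elements of $S$ sum to zero. If $\delta_1,\dots,\delta_4\in S$ sum to zero, then one of $\delta_1+\delta_2$, $\delta_2+\delta_3$, $\delta_1+\delta_3$ is zero.

Moreover, $S$ has a partition $(S_c)_{c\in\cC}$ such that $S_{\bar c}=-S_c$, $|S_c|=q^{2m-o(1)}$ and, for all $\phi,\psi\colon\F_Q^2\to\mathbb{R}$,
\begin{equation}\label{mixing}
\biggl|\sum_{x'-x\in S_c}\phi(x)\psi(x')-\frac{|S_c|}{q^{4m}}\sum_{x,x'}\phi(x)\psi(x')\biggr|\le q^{m+o(1)}\Bigl(\sum_x\phi(x)^2\sum_x\psi(x)^2\Bigr)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The first two statements follow from the identities $x^3+y^3-(x+y)^3=-3xy(x+y)$ and
\[
x^3+y^3+z^3-(x+y+z)^3=-3(x+y)(y+z)(x+z).
\]
For each pair $\{\delta,-\delta\}\subset S$, independently choose a uniformly random colour $c$ and put $\delta$ in $S_c$ and $-\delta$ in $S_{\bar c}$. By Hoeffding's inequality and a union bound, with high probability the sum of each character of $\F_Q^2$ over each $S_c$ is within $\sqrt Q\log Q$ of $1/|\cC|$ times its sum over $S$. The trivial character gives the size of $S_c$. By Weil's bound~\cite[Theorem 5.38]{LN}, the sum of any other character over $S$ has modulus at most $2\sqrt Q+1$. Hence all non-trivial character sums over $S_c$ have modulus at most $q^{m+o(1)}$, and \eqref{mixing} follows from Parseval's identity.
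\end{proof}

\subsection*{Sites and hubs}

Let $\Omega$ be the space of polynomials over $\F_q$ of degree less than $N$. Let $\gamma$ generate $\F_q^*$ and put $Y=\{\gamma^{sk}:0\le k<\lfloor(q-1)/s\rfloor\}$. For $y\in Y$, let $W_y\subset\Omega$ consist of the polynomials vanishing at $y,\gamma y,\dots,\gamma^{s-1}y$. Then $\dim W_y=m$. For distinct $y,y'$ these sets of points are disjoint, so $W_y\cap W_{y'}=\{0\}$.

A \emph{site} is a pair $(y,f+W_y)$ with $y\in Y$ and $f\in\Omega$. The next lemma is a form of the list recovery of folded Reed--Solomon codes. Its proof is that of Guruswami and Rudra~\cite{GR}, and its use as an expansion property follows Guruswami, Umans and Vadhan~\cite{GUV}.

\begin{lemma}\label{recovery}
Let $\ell\le s$ and let $T$ be a set of at most $q^\ell$ sites. At most $q^\ell$ polynomials $f\in\Omega$ satisfy $(y,f+W_y)\in T$ for at least $q^{1-1/(4N)}$ values of $y$.
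\end{lemma}

\begin{proof}
Each site $(y,f+W_y)\in T$ determines a point $(y,f(y),f(\gamma y),\dots,f(\gamma^{\ell-1}y))$. Let $k=\lceil q^{1-1/(2N)}\rceil$. As $k^{\ell+1}>q^\ell$, some non-zero polynomial $P(X,Z_0,\dots,Z_{\ell-1})$ of degree less than $k$ in each variable vanishes at all these points. If $f$ is as in the statement, then $P(X,f(X),\dots,f(\gamma^{\ell-1}X))$ has degree at most $N^2k<q^{1-1/(4N)}$, and so is identically zero.

Take $\xi$ in the algebraic closure with $\xi^{q-1}=\gamma$. Then $\xi^{q^j}=\gamma^j\xi$, so $\xi$ has degree $q-1$ over $\F_q$ and $f(\gamma^j\xi)=f(\xi)^{q^j}$. Thus $f(\xi)$ is a root of $P(\xi,Z,Z^q,\dots,Z^{q^{\ell-1}})$. Since $k\le q-1$, this polynomial in $Z$ is non-zero and has degree less than $q^\ell$. Finally, $f(\xi)$ determines $f$.
\end{proof}

\noindent Fix a subspace $D\subset\Omega$ of dimension $4m$ that meets every $W_y+W_{y'}$ only in zero. A random subspace works: these sums contain at most $q^{2m+2}$ non-zero vectors, each of which lies in $D$ with probability at most $q^{-2m-3}$. We then have
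\begin{equation}\label{intersection}
(D+W_y)\cap(D+W_{y'})=D\qquad\text{for } y\ne y'.
\end{equation}
Identify the additive group of $D$ with $\F_Q^2$, so that $S\subset D$.

Choose disjoint sets $Y_1,\dots,Y_\Delta\subset Y$, each of size $\lfloor|Y|/\Delta\rfloor=\Theta(q)$. An \emph{$i$-hub} is a pair $(y,f+D+W_y)$ with $y\in Y_i$ and $f\in\Omega$. The sets $H_i$ of $i$-hubs are pairwise disjoint, and $|H_i|\le q^{m+4}$.

\section{Colouring pairs of hubs}\label{sec:colour}

We need a colouring of the pairs of hubs in which every colour is common between any two moderately large sets. A random colouring has this property, but cannot be combined with \eqref{mixing}. We therefore ask for the property to be witnessed by a short sum of product functions. The colouring is defined by the fluctuations of inner products, in the spirit of the lower bound for the gap Hamming problem~\cite{CR}.

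For $I\subset[\Delta]$ write $H_I=\prod_{j\in I}H_j$. A random tuple $\bh=(h_j)_{j\in I}\in H_I$ is \emph{spread} if each $h_j$ takes each value with probability at most $q^{-1/(2\Delta)}$.

\begin{lemma}\label{colouring}
There is a partial map $\kappa$ from ordered pairs of hubs to $\cC$ such that $\kappa(h,h')=c$ if and only if $\kappa(h',h)=\bar c$, and with the following property. For all $I\subset[\Delta]$ and $c\in\cC$ there is a function $F\colon H_I\times H_I\to\mathbb{R}$ such that
\begin{enumerate}[label=\textnormal{(\alph*)}, nosep]
\item if $F(\bh,\bh')>0$, then $\kappa(h_j,h'_l)=c$ for all $j,l\in I$;
\item $F(\bh,\bh')=\sum_T w_T\phi_T(\bh)\psi_T(\bh')$, where $\phi_T,\psi_T$ take values $\pm1$ and $\sum_T|w_T|\le q^{o(1)}$;
\item $\E F(\bh,\bh')\ge1/4$ whenever $\bh$ and $\bh'$ are independent and spread.
\end{enumerate}
\end{lemma}

\noindent Note that $\kappa(h,h)$ is never defined, because $\bar c\ne c$.

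\begin{proof}
Let $d=\lceil(\log q)^{10}\rceil$ and $r=2\lceil\log_2(16\Delta^2|\cC|)\rceil=O((\log q)^{3/4})$. Then
\[
M:=\bigl((\Delta^2+1)d\bigr)^{2r\Delta^2}=q^{o(1)}.
\]
For each hub $h$, each $l\in[\Delta]$ and each $c\in\cC$, choose $x(h,l,c)\in\{\pm1\}^d$ uniformly and independently. For $h\in H_j$ and $h'\in H_l$, set
\[
X_c(h,h')=\langle x(h,l,c),x(h',j,\bar c)\rangle .
\]
Let $\kappa(h,h')=c$ if $|X_c(h,h')|>|X_{c'}(h,h')|$ for every $c'\ne c$. The required symmetry holds as $X_c(h,h')=X_{\bar c}(h',h)$. If $I$ is empty we take $F=1$, so suppose it is not.

A \emph{block} is a triple $b=(j,l,c)\in I\times I\times\cC$, and we write $X_b(\bh,\bh')=X_c(h_j,h'_l)$. Let $B$ be a set of at most $\Delta^2+1$ blocks. Define $a(\bh)$ and $a'(\bh')$ in $\{\pm1\}^{B\times[d]}$ by concatenating, over $(j,l,c)\in B$, the vectors $x(h_j,l,c)$ and $x(h'_l,j,\bar c)$ respectively. For $T\subset B\times[d]$, write $a^T$ for the product of the coordinates of $a$ in $T$.

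\medskip\noindent\emph{Step 1: spread tuples have small Fourier weight.} We show that the vectors can be fixed so that, for all $I$ and $B$, all $1\le k\le2r\Delta^2$ and every spread $\bh$,
\begin{equation}\label{level}
\sum_{|T|=k}\bigl(\E\,a(\bh)^T\bigr)^2\le(\log q)^{3k},
\end{equation}
and likewise for $a'$.

Fix $I$, $B$ and $k$, and consider the polynomials $P(a)=\sum_{|T|=k}p_Ta^T$ with $\sum p_T^2=1$. They form the unit sphere of a space of dimension at most $M$, so have a $1/2$-net of size at most $5^M$. Call a tuple $\bh\in H_I$ \emph{bad for $P$} if $|P(a(\bh))|>(3\log q)^k$. For a fixed tuple, $a(\bh)$ is uniformly distributed. Hypercontractivity~\cite[Theorem 9.21]{ODonnell} gives $\|P\|_p\le(p-1)^{k/2}$ for $p\ge2$. Taking $p=(\log q)^2$, Markov's inequality shows that a fixed tuple is bad with probability at most $e^{-(\log q)^2}$.

Call two tuples \emph{disjoint} if they differ in every coordinate. Pairwise disjoint tuples have mutually independent vectors $a(\bh)$. So the probability that some $P$ in the net has $M$ pairwise disjoint bad tuples is at most
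\[
\bigl(5q^{(m+4)\Delta}e^{-(\log q)^2}\bigr)^M\le q^{-1}.
\]
There are $q^{o(1)}$ choices of $(I,B,k)$, so we may fix the vectors so that this never happens, for either $a$ or $a'$.

Now let $\bh$ be spread and let $P$ be in the net. Every bad tuple shares a coordinate with a member of a maximal family of pairwise disjoint bad tuples. Hence $\bh$ is bad with probability at most $\Delta Mq^{-1/(2\Delta)}$. Since $|P|\le\sqrt M$ everywhere, $|\E P(a(\bh))|\le(3\log q)^k+1$. The square root of the left side of \eqref{level} is at most twice the maximum of $|\E P(a(\bh))|$ over the net, and \eqref{level} follows.

\medskip\noindent\emph{Step 2: moments.} Let $X=z_1+\dots+z_d$ be a sum of independent uniform signs and put $\sigma_\rho=\E X^\rho$. We claim that, for even integers $0\le\rho_b\le2r$ with $\sum_{b\in B}\rho_b\le2r\Delta^2$ and for independent spread $\bh,\bh'$,
\begin{equation}\label{moments}
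\frac12\prod_{b\in B}\sigma_{\rho_b}\le\E\prod_{b\in B}X_b(\bh,\bh')^{\rho_b}\le\frac32\prod_{b\in B}\sigma_{\rho_b}.
\end{equation}

Let $\rho$ be even and let $T\subset[d]$ have size $k$. The coefficient of $z^T$ in the multilinear expansion of $X^\rho$ is non-negative, and vanishes unless $k$ is even and $k\le\rho$. In that case it equals
\[
\rho!\,[t^\rho](\sinh t)^k(\cosh t)^{d-k}\le\rho!\,[t^{\rho-k}](\cosh t)^d\le\rho^k\sigma_{\rho-k}\le\bigl(\rho/\sqrt d\bigr)^k\sigma_\rho .
\]
Here we used that $\sinh t\le t\cosh t$ coefficientwise, and that $\sigma_{\rho-k}\sigma_2^{k/2}\le\sigma_\rho$ by H\"older's inequality. Multiplying over the blocks gives
\[
\prod_{b\in B}X_b^{\rho_b}=\sum_{T\subset B\times[d]}g_T\,a(\bh)^Ta'(\bh')^T,\qquad g_\emptyset=\prod_{b\in B}\sigma_{\rho_b},\qquad 0\le g_T\le\bigl(2r/\sqrt d\bigr)^{|T|}g_\emptyset .
\]
Only sets of size at most $2r\Delta^2$ occur, and $\sum_Tg_T=d^{\sum\rho_b}\le M$. By independence, Cauchy--Schwarz and \eqref{level}, the expectation in \eqref{moments} differs from $g_\emptyset$ by at most
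\[
g_\emptyset\sum_{k\ge1}\bigl(2r(\log q)^3/\sqrt d\bigr)^k\le g_\emptyset/2,
\]
as claimed.

\medskip\noindent\emph{Step 3: the function $F$.} Given $c$, let $G_0=\prod_{j,l\in I}X_{(j,l,c)}^{2r}$. For a block $b=(j,l,c')$ with $c'\ne c$, obtain $G_b$ from $G_0$ by replacing the factor $X_{(j,l,c)}^{2r}$ with $X_{(j,l,c)}^rX_b^r$. Define $F=G_0-\sum_bG_b$, where the sum is over all such blocks.

If $F>0$, then $G_0>G_b\ge0$ for each $b=(j,l,c')$, so $|X_{(j,l,c)}|>|X_b|$. This proves (a). The expansions in Step~2 give (b), with $\sum|w_T|\le\Delta^2|\cC|M$.

For (c), counting pairings gives $\sigma_r\le(r-1)!!\,d^{r/2}$ and
\[
\sigma_{2r}\ge(2r-1)!!\,d(d-1)\cdots(d-r+1)\ge\tfrac12(2r-1)!!\,d^r.
\]
Therefore
\[
\frac{\sigma_r^2}{\sigma_{2r}}\le2\prod_{i=1}^{r/2}\frac{2i-1}{r+2i-1}\le2^{1-r/2}\le\frac1{8\Delta^2|\cC|}.
\]
Applying \eqref{moments} to each term of $F$, we get $\E F\ge\sigma_{2r}^{|I|^2}\bigl(\frac12-\frac32\cdot\frac18\bigr)\ge\frac14$.
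\end{proof}

\section{Proof of main result}\label{sec:proof}

We first define a large graph $\cG$, from which $G$ will be sampled. Its vertex set is
\[
\cV=\Omega\times Y_1\times\dots\times Y_\Delta\times V(\Lambda).
\]
Let $\mu$ be the product probability measure on $\cV$ which is $\nu$ on the last factor and uniform on the others. A vertex $v=(f_v,y_1,\dots,y_\Delta,z_v)$ has \emph{label} $z_v$. For each $i\in[\Delta]$ it lies in the \emph{$i$-site} $(y_i,f_v+W_{y_i})$ and in the $i$-hub $h_i(v)=(y_i,f_v+D+W_{y_i})$. Two vertices are \emph{twins} if they have the same $i$-site for some $i$.

Let $J(u,v)=\{i:h_i(u)=h_i(v)\}$. If $i\in J(u,v)$, then $f_v-f_u\in D\oplus W_{y_i}$, and we let $\delta(u,v)$ be its component in $D$. This does not depend on $i$, because $f_v-f_u\in D$ when $|J(u,v)|\ge2$, by \eqref{intersection}. For vertices in a common $i$-hub we have $\delta(u,v)+\delta(v,w)=\delta(u,w)$, and $\delta(u,v)=0$ exactly when $u$ and $v$ have the same $i$-site.

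\begin{definition}\label{host}
An ordered pair $(u,v)$ of vertices has \emph{colour $c$} if
\begin{enumerate}[label=\textnormal{(E\arabic*)}, nosep]
\item $J(u,v)=J_c$ and $\delta(u,v)\in S_c$;
\item $z_u\in L_c$ and $z_v\in R_c$;
\item $\kappa(h_j(u),h_l(v))=c$ for all $j,l\in[\Delta]\setminus J_c$.
\end{enumerate}
The edges of $\cG$ are the pairs that have a colour.
\end{definition}

\noindent A pair has at most one colour, as the sets $S_c$ are disjoint. If $(u,v)$ has colour $c$, then $u\ne v$ and $(v,u)$ has colour $\bar c$. So $\cG$ is a simple graph.

\begin{lemma}\label{cycles}
The graph $\cG$ has no triangle, and each of its four-cycles contains a pair of twins.
\end{lemma}

\begin{proof}
Consider a cycle $v_1v_2\cdots$ of length three or four. Let $c_k$ be the colour of $(v_k,v_{k+1})$, with indices read cyclically, and put $J_k=J_{c_k}$ and $\delta_k=\delta(v_k,v_{k+1})$. Say that the $k$th edge \emph{moves} $i$ if $i\notin J_k$. By following the $i$-hub around the cycle, we see that $i$ cannot be moved by exactly one edge. If exactly two edges move $i$, they pass between the same two $i$-hubs in opposite directions. By (E3), their colours are then reverses of each other, so they have the same set $J$.

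Suppose the cycle is a triangle. If some $i$ is not moved, then $\delta_1+\delta_2+\delta_3=0$, contrary to Lemma~\ref{sidon}. So every index is moved by at least two edges. Considering an index in $J_1$ gives $J_2=J_3$. But then an index in $J_2$ is moved by at most one edge, a contradiction.

Now suppose it is a four-cycle. We first observe that
\begin{equation}\label{parallelogram}
\text{we cannot have both } c_3=\bar c_1 \text{ and } c_4=\bar c_2 .
\end{equation}
Indeed, (E2) would give $z_{v_1}\in L_{c_1}\cap L_{c_2}$ and $z_{v_3}\in R_{c_1}\cap R_{c_2}$. The bicliques of $\Lambda$ are edge-disjoint, so $(L_{c_1},R_{c_1})=(L_{c_2},R_{c_2})$. This is impossible, since $z_{v_2}\in R_{c_1}\cap L_{c_2}$. (The same property of biclique partitions is used in a different setting in~\cite{AHHM}.)

\emph{Case 1: some index is not moved.} The cycle lies in one hub, so $\delta_1+\dots+\delta_4=0$ and we apply Lemma~\ref{sidon}. If $\delta_1+\delta_3=0$, then also $\delta_2+\delta_4=0$, contradicting \eqref{parallelogram}. Hence $\delta_1+\delta_2=0$ or $\delta_2+\delta_3=0$, and two opposite vertices are twins.

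\emph{Case 2: the sets $J_1,\dots,J_4$ are pairwise disjoint.} Take $j\in J_4$ and $l\in J_2$. Neither lies in $J_1\cup J_3$, so (E3) gives
\[
c_1=\kappa(h_j(v_1),h_l(v_2))=\kappa(h_j(v_4),h_l(v_3))=\bar c_3 .
\]
Thus $J_1=J_3$, a contradiction.

\emph{Case 3: neither of the above.} Some index $i$ is moved by exactly two edges, and these have reverse colours. An index $j$ in their common set $J$ must be moved by exactly the other two edges, which therefore also have reverse colours. By \eqref{parallelogram}, each of these two pairs consists of adjacent edges. After relabelling, the first two edges move $j$ but not $i$, and the last two move $i$ but not $j$. So $v_1,v_2,v_3$ share an $i$-hub and $v_3,v_4,v_1$ share a $j$-hub, giving
\[
\delta_1+\delta_2=\delta(v_1,v_3)=-(\delta_3+\delta_4).
\]
As $J_3$ differs from $J_1=J_2$, neither $\delta_1+\delta_3$ nor $\delta_2+\delta_3$ is zero. Lemma~\ref{sidon} gives $\delta_1+\delta_2=0$, so $v_1$ and $v_3$ are twins.
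\end{proof}

\noindent Next we show that even rather sparse sets span many edges.

\begin{lemma}\label{supersaturation}
Every $U\subset\cV$ with $\mu(U)\ge q^{-2m+7}$ contains a vertex $u$ with $\mu(\Gamma(u)\cap U)\ge q^{-3m-6}\mu(U)$.
\end{lemma}

\begin{proof}
\emph{Choosing a hub.} Call a site \emph{heavy} if the vertices of $U$ lying in it have measure more than $q^{-4m-8}\mu(U)$. There are at most $\Delta q^{4m+8}\le q^{4m+9}$ heavy sites. Apply Lemma~\ref{recovery} to them with $\ell=4m+9\le s$. The coordinates $f,y_1,\dots,y_\Delta$ are independent under $\mu$, so the vertices of $\cV$ whose $\Delta$ sites are all heavy have measure at most
\[
q^{4m+9-N}+\prod_{i=1}^\Delta\frac{q^{1-1/(4N)}}{|Y_i|}=q^{-2m+6}+O(q^{-N})\le\frac{\mu(U)}2 .
\]
Hence, for some $i$, the vertices of $U$ whose $i$-site is not heavy have measure at least $\mu(U)/(2\Delta)$. Partition them by their $i$-hubs and let $Z$ be the part of largest measure, so that $\mu(Z)\ge q^{-m-4}\mu(U)/(2\Delta)$.

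Set $J=\{i\}$. As long as there is some $j\notin J$ and a $j$-hub containing at least a $q^{-1/\Delta}$ fraction of the measure of $Z$, restrict $Z$ to that hub and add $j$ to $J$. This stops after fewer than $\Delta$ steps, at which point
\[
\mu(Z)\ge q^{-m-5}\mu(U)/(2\Delta)>2q^{-3m}.
\]

\emph{Choosing a colour.} Some biclique of $\Lambda$, with sides $L$ and $R$, is such that both
\[
Z_L=\{v\in Z:z_v\in L\}\qquad\text{and}\qquad Z_R=\{v\in Z:z_v\in R\}
\]
have measure at least $\mu(Z)/(2K)$. Otherwise, delete the smaller of these two sets for every biclique. What remains has measure at least $\mu(Z)/2>q^{-3m}$, and its labels form an independent set of $\Lambda$. This contradicts Corollary~\ref{labels}.

Let $c=(J,L,R)$ and $I=[\Delta]\setminus J$, and take $F$ from Lemma~\ref{colouring}. Choose $u\in Z_L$ and $v\in Z_R$ independently, according to $\mu$ conditioned on these sets. The tuples $\bh(u)=(h_j(u))_{j\in I}$ and $\bh(v)$ are spread, because $2Kq^{-1/\Delta}\le q^{-1/(2\Delta)}$.

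If $F(\bh(u),\bh(v))>0$, then (E3) holds by Lemma~\ref{colouring}(a). In particular, $h_j(u)\ne h_j(v)$ for $j\in I$, so $J(u,v)=J$. If also $\delta(u,v)\in S_c$, then $uv$ is an edge. Since $F\le q^{o(1)}$ by Lemma~\ref{colouring}(b),
\begin{equation}\label{minorant}
\mathbb{P}(uv\in E(\cG))\ge q^{-o(1)}\,\E\bigl[\mathbf 1_{\delta(u,v)\in S_c}F(\bh(u),\bh(v))\bigr].
\end{equation}

\emph{Counting edges.} Fix $v_0\in Z$ and write $p(w)=\delta(v_0,w)$ for $w\in Z$, so that $\delta(u,v)=p(v)-p(u)$. The value $p(w)$ determines the $i$-site of $w$, which is not heavy. So each of $p(u)$ and $p(v)$ takes each value with probability at most
\[
\theta=\frac{2Kq^{-4m-8}\mu(U)}{\mu(Z)}\le q^{-3m-3+o(1)}.
\]
For each term in Lemma~\ref{colouring}(b), apply \eqref{mixing} with
\[
\phi(x)=\E\bigl[\phi_T(\bh(u))\mathbf 1_{p(u)=x}\bigr],\qquad\psi(x)=\E\bigl[\psi_T(\bh(v))\mathbf 1_{p(v)=x}\bigr].
\]
Both $\sum\phi(x)^2$ and $\sum\psi(x)^2$ are at most $\theta$. Summing with the weights $w_T$ and using Lemma~\ref{colouring}(c), the expectation in \eqref{minorant} is at least
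\[
\frac{|S_c|}{q^{4m}}\,\E F(\bh(u),\bh(v))-q^{m+o(1)}\theta\ge q^{-2m-o(1)}-q^{-2m-3+o(1)}=q^{-2m-o(1)}.
\]
So some $u\in Z_L$ has $\mu(\Gamma(u)\cap U)\ge q^{-2m-o(1)}\mu(Z_R)\ge q^{-3m-5-o(1)}\mu(U)$.
\end{proof}

\noindent It remains to sample. This step is standard: we use the containers of Kleitman and Winston~\cite{KW}, in the manner of~\cite{AR,MuV}.

\begin{proof}[Proof of Theorem~\ref{main}]
Given $A\subset\cV$, run the following procedure, starting from $U=\cV$ and $A^*=\emptyset$. While $\mu(U)\ge q^{-2m+7}$, choose $u\in U$ maximising $\mu(\Gamma(u)\cap U)$, breaking ties by a fixed order, and remove $u$ from $U$. If $u\in A$, also add $u$ to $A^*$ and remove $\Gamma(u)$ from $U$. Write $U(A)$ for the final set $U$.

We always have $\mu(U(A))<q^{-2m+7}$. Also $U(A^*)=U(A)$, since the two runs are identical. By Lemma~\ref{supersaturation}, each addition to $A^*$ multiplies $\mu(U)$ by at most $1-q^{-3m-6}$, so $|A^*|\le q^{3m+7}$. If $A$ is independent, then $A\subset A^*\cup U(A^*)$.

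Let $n_0=q^{5m}$ and sample $v_1,\dots,v_{n_0}$ independently from $\mu$. Fix a set $T$ of at most $q^{3m+7}$ indices and condition on $(v_k)_{k\in T}$. The number of other samples lying in $U(\{v_k:k\in T\})$ is binomial with mean at most $q^{3m+7}$. It is therefore at least $q^{3m+8}$ with probability at most $(e/q)^{q^{3m+8}}$. There are at most $(n_0+1)^{q^{3m+7}}$ choices of $T$, so with probability $1-o(1)$ this happens for none of them. In that event, every independent set of $\cG$ among the samples has size at most $2q^{3m+8}$.

Two samples are twins with probability at most $\Delta q^{-s}=\Delta q^{-5m-3}$, where equal samples count as twins. So with probability $1-o(1)$ there are at most $n_0/2$ pairs of twins. Fix an outcome with both properties and delete one sample from each such pair. By Lemma~\ref{cycles}, the remaining samples induce a graph with no $C_3$ or $C_4$. It has at least $q^{5m}/2$ vertices and independence number at most $2q^{3m+8}$.

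Given $\varepsilon$, choose $m\ge6$ with $8/(5m)<\varepsilon$. For large $n$, Bertrand's postulate gives a prime $q$ with $2n\le q^{5m}=O(n)$. An $n$-vertex induced subgraph $G$ of the graph above has
\[
\alpha(G)\le2q^{3m+8}=O\bigl(n^{3/5+8/(5m)}\bigr),
\]
which is at most $n^{3/5+\varepsilon}$ for large $n$.
\end{proof}

\begin{remark}
Changing the parameters will not take this argument beyond $5/3$. With a Sidon set of size $Q$ and about $h$ hubs, it bounds the independence number by about $hQ$. It allows a sample of about $\min\{hQ^2,h^2Q^{3/2}\}$ vertices, where the first term comes from avoiding twins and the second from \eqref{mixing}. The exponent is largest when $h=Q^{1/2}$, which is the choice made above. It remains open whether $R(C_4,K_t)=t^{2-o(1)}$, and where in $[1/3,3/8]$ the Erd\H{o}s--Hajnal exponent of $C_4$ lies.
\end{remark}

\end{document}
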